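\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\numberwithin{equation}{subsection}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ow}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\rk}{rk}

\title{Geometric local $\varepsilon$-factors over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

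\begin{document}

\begin{abstract}
We construct local $\eps$-factors for families of \'etale sheaves on curves over any excellent noetherian base on which $\ell$ is invertible, with no restriction on the characteristic or the ramification. They are canonical objects of a Picard groupoid of Kummer sheaves. Additivity, induction and the product formula hold as canonical isomorphisms, compatible with base change. In characteristic $p$, an additive character turns these objects into graded lines which refine Guignard's geometric local $\eps$-factors. When $2$ is invertible we obtain an $\eps$-factorization with no correction term, as asked for by Beilinson. We show that this stronger statement fails in characteristic $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}\label{1.1}
Langlands and Deligne \cite{De73} constructed local $\eps$-factors over local fields with finite residue field. Laumon \cite{La87} proved that they compute the determinant of the cohomology of a sheaf on a curve over a finite field. Yasuda \cite{Ya} and Guignard \cite{Gu} extended both results to perfect fields of characteristic $p>0$. The main theorem of Guignard (\cite{Gu}, Th.~1.7) attaches a Galois character $\eps(T,\F,\omega)$ to a sheaf $\F$ and a $1$-form $\omega$ on a henselian trait $T$. This character is additive, satisfies an induction formula, and enters a product formula (\cite{Gu}, Th.~1.9).

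These results are limited in two ways. The first concerns the base. Takeuchi \cite{Ta2} proved that local $\eps$-factors vary continuously in families of characteristic $p$, and discussed the question of mixed characteristic. In characteristic $0$ one has Saito's global formula in terms of Jacobi sums \cite{Sa94}, and Takeuchi's local factors modulo roots of unity \cite{Ta1}.

The second is that these results are equalities of characters. Deligne \cite{De80} proposed that local factors should be lines, and the product formula a canonical isomorphism. Beilinson \cite{Be} developed this program for de Rham and Betti cohomology and asked for an \'etale version (\cite{Be}, 0.6(ii)). Yang and Zhao (\cite{YZ}, 1.2) record the problem as open even for curves, and expect the solution to take values in a gerbe. We remove both limitations.

\subsection{}\label{1.2}
Let $\Lambda$ be a finite commutative local ring, with residue field $\kappa$ of characteristic $\ell$. A \emph{base} is an excellent noetherian $\mathbb{Z}[1/\ell]$-scheme $S$. A \emph{curve} is a smooth separated $S$-scheme $X$ of finite type and of pure relative dimension $1$.

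A \emph{perverse family} on $X$ is an object $P$ of $D_{\mathrm{ctf}}(X,\Lambda)$ such that:
\begin{enumerate}
\item $P$ is universally locally acyclic (ULA) over $S$;
\item $P\otimes^L\kappa$ is perverse on each geometric fiber;
\item $P$ is lisse outside a closed subset which is finite over $S$.
\end{enumerate}
On its lisse locus, $P=F[1]$ for a local system $F$ of free $\Lambda$-modules, whose rank $r$ we assume constant. An \emph{exact sequence} of perverse families is a short exact sequence of relative perverse sheaves \cite{HS}. If $S$ is the spectrum of a field and $\Lambda$ is a field, perverse families generate the Grothendieck group of all constructible sheaves on a connected curve.

A \emph{quadruple} $(X,Z,P,\omega)$ consists of a curve $X$, a closed subset $Z$ finite over $S$, a perverse family $P$ lisse on $X\setminus Z$, and a generator $\omega$ of $\Omega^1_{X/S}$ on $X\setminus Z$. The points of $Z$ may collide, and tame points in characteristic $0$ may specialize to a wild point. At a point $z$ of a geometric fiber, we denote by $v_z(\omega)$ the order of $\omega$, and by
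$$a_z(P)=r+\sw_z(F)-\rk(P[-1]_z)$$
the conductor of $P$.

\subsection{}\label{1.3}
A \emph{line} is a local system of free $\Lambda$-modules of rank $1$. A \emph{Kummer sheaf} over $S$ is a local system on $\mathbb{G}_{m,S}$ which, \'etale locally on $S$, becomes constant after pullback by $x\mapsto x^e$, for some $e$ invertible on $S$. A Kummer line is the tensor product of its fiber at $1$ and of the standard Kummer sheaf $\K_\chi$ attached to a character $\chi$ of some $\mu_e$. We call $\chi$ its \emph{type}.

Let $\G(S)$ be the groupoid of pairs $(n,\Lc)$, where the \emph{degree} $n$ is a locally constant integer and $\Lc$ is a Kummer line. Local additive convolution makes it a Picard groupoid, cf.~\ref{3.6}, whose product we write $\otimes$. The objects of trivial type form the usual Picard groupoid of graded lines. Thus $\G$ is a union of $\Lambda^\times$-gerbes, indexed by degrees and types. We write $A/B$ for the internal Hom from $B$ to $A$.

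\begin{teo}[cf.~\ref{5.3}]\label{1.4}
To every quadruple over every base $S$ is attached an object $\eps_Z(P,\omega)$ of $\G(S)$. It is functorial for isomorphisms, and commutes with base change and with extension of $\Lambda$. At a geometric point $s$, its degree is $\sum_{z\in Z_s}a_z(P)$, and its type is the product of the tame parts of the local monodromy characters of $\det F$. The following canonical isomorphisms hold, and commute with base change.
\begin{itemize}
\item[$(i)$] The object $\eps_Z$ depends only on an \'etale neighbourhood of $Z$, and is unchanged when $Z$ is enlarged. We have $\eps_{Z_1\sqcup Z_2}\cong\eps_{Z_1}\otimes\eps_{Z_2}$, compatibly with the associativity and commutativity constraints.
\item[$(ii)$] An exact sequence $0\to P'\to P\to P''\to0$ gives
$$\eps_Z(P,\omega)\cong\eps_Z(P',\omega)\otimes\eps_Z(P'',\omega).$$
\item[$(iii)$] If $P=i_*N$ for a section $i$, then $\eps_Z(P,\omega)\cong\det N$, in degree $\rk N$. If $P$ is lisse, then $\eps_Z(P,\omega)\cong\Nm_{\mathrm{div}(\omega)/S}(\det F)$, in degree $0$. For a Kummer line $\Lc$, we have $\eps_{\{0\}}(j_!\Lc[1],dx)\cong(1,\Lc)$.
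\item[$(iv)$] For a unit $g$ on $X\setminus Z$, we have $\eps_Z(P,g\omega)\cong\eps_Z(P,\omega)\otimes\langle\det F,g\rangle_Z$, where the last factor is the local symbol of Section \ref{s4}.
\item[$(v)$] For a local system $N$ of free modules on $S$, we have
$$\eps_Z(P\otimes N,\omega)\cong\eps_Z(P,\omega)^{\otimes\rk N}\otimes(\det N)^{\otimes a},$$
where $\det N$ is in degree $0$ and $a=\sum_{z\in Z_s}(a_z(P)+rv_z(\omega))$.
\item[$(vi)$] Let $\pi:X'\to X$ be a finite morphism of curves, \'etale over $X\setminus Z$. For a perverse family $P'$ of rank $r$ on $X'$, lisse outside $\pi^{-1}Z$, we have
$$\eps_{\pi^{-1}Z}(P',\pi^*\omega)\cong\eps_Z(\pi_*P',\omega)\,/\,\eps_Z(\pi_*\Lambda^r[1],\omega),$$
transitively in $\pi$ and compatibly with $(ii)$.
\end{itemize}
\end{teo}

For $X$ proper, let $\det R\Gamma(X,P)$ be the graded determinant of the direct image of $P$ on $S$.

\begin{teo}[cf.~\ref{6.4}]\label{1.5}
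For every quadruple with $X$ proper over $S$, there is an isomorphism
$$\eps_Z(P,\omega)\cong\det R\Gamma(X,P)\,/\,\det R\Gamma(X,\Lambda^r[1]).$$
These isomorphisms are functorial, commute with base change, and are compatible with $(i)$, $(ii)$, $(vi)$, and with $(iv)$ through the reciprocity law \ref{4.4}. For $P=\Lambda[1]$ and for $P=i_*N$ they are the obvious ones. These properties determine them uniquely.
\end{teo}

As in \cite{Gu}, the last two formulas contain a correction term coming from the constant sheaf. Beilinson's format has no such term, and it can be achieved away from $2$.

\begin{teo}[cf.~\ref{7.4}, \ref{7.5}]\label{1.6}
Over bases on which $2$ is invertible, there are canonical objects $\theta_Z(\omega)$ of $\G(S)$, commuting with base change and satisfying $(i)$, with the following properties. The object $\E_Z(P,\omega)=\eps_Z(P,\omega)\otimes\theta_Z(\omega)^{\otimes r}$ is a determinant functor of $P$. There are canonical isomorphisms
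$$\E_Z(\pi_*P',\omega)\cong\E_{\pi^{-1}Z}(P',\pi^*\omega),\qquad \E_Z(P,\omega)\cong\det R\Gamma(X,P),$$
the second one for $X$ proper. They are compatible with base change, with exact sequences and with each other.
\end{teo}

\begin{teo}[cf.~\ref{8.1}]\label{1.7}
Let $\psi:\mathbb{F}_p\to\Lambda^\times$ be a non trivial character. Over bases of characteristic $p$, the formula
$$G_\psi(n,\Lc)=\bigl(n,H^1_c(\Gm,\Lc\otimes\Lc_\psi^{-1})\bigr)$$
defines a symmetric monoidal functor from $\G$ to graded lines.

Assume that $S$ is the spectrum of a perfect field, that $\Lambda$ is a field, that $Z$ is a rational point with henselization $T$, and that $P=\F[1]$ for a sheaf $\F$. Then the Galois character of $G_\psi\eps_Z(P,\omega)$ is $\eps(T,\F,\omega)\,\eps(T,\Lambda,\omega)^{-r}$.
\end{teo}

By passage to the limit, these theorems also hold when $\Lambda$ is the ring of integers of a finite extension of $\mathbb{Q}_\ell$. Theorems \ref{1.4} and \ref{1.5} apply to the twisted sheaves of \cite{Gu} by functoriality, since a scalar $c$ acts on $\eps_Z(P,\omega)$ by $c^a$.

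For example, let $S$ be connected and of finite type over $\mathbb{Z}[1/\ell]$, and assume that $\det F$ extends to a line on $X$. Then $\eps_Z(P,\omega)$ is a graded line, of some degree $n$. At a closed point $s$, take $(-1)^n$ times the product over $Z_s$ of the Deligne--Langlands constants of $P[-1]-\Lambda^r$. By (\cite{Gu}, Th.~1.8), these numbers are the Frobenius values of a single character of $\pi_1(S)$, across all residue characteristics.

Neither the gerbes nor the hypothesis on $2$ can be avoided.

\begin{prop}[cf.~\ref{8.2}, \ref{8.3}]\label{1.8}
Let $\ell$ be odd.
\begin{itemize}
\item[(a)] Over $\mathbb{Q}$, no functorial rule with values in graded lines satisfies $(i)$, the lisse case of $(iii)$, and the formula of Theorem \ref{1.5}.
\item[(b)] Over bases of characteristic $2$, no functorial rule $\E_Z(\Lambda[1],\omega)$ with values in $\G$, commuting with base change and satisfying $(i)$, has the property $\E_Z(\Lambda[1],\omega)\cong\det R\Gamma(\PP^1,\Lambda[1])$ on $\PP^1$.
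\end{itemize}
\end{prop}

We do not give an axiomatic characterization of the objects $\eps_Z(P,\omega)$ themselves, and we do not treat complexes which are not perverse families.

\subsection{}\label{1.9}
We outline the construction. A function $f$ defines vanishing cycles $\Phi(P,f)$ on a germ of affine line. Their top exterior power \emph{for local convolution} is a Kummer line $\Det\Phi(P,f)$. After correction by a local symbol, it varies in a lisse way over a vector space of functions $f$, deprived of a subset of codimension at least $2$. It is tame under scaling of $f$, hence constant. This proves independence of $f$ and the induction formula at once. In particular it gives a direct proof of the induction property of Laumon's formula, whose absence is noted in (\cite{Gu}, 1.2). The product formula on $\PP^1$ follows by making all singular points collide.

Several ideas come from earlier work. The computation of a determinant as a top exterior power through a K\"unneth formula is Deligne's (\cite{De74}, \cite{De80}; see \cite{OR}). Convolution determinants on tori appear in \cite{GL}. Local convolution is due to Deligne and Laumon (\cite{La87}, 2.7), and we rely on Illusie's treatment \cite{Il17}. The category $\cA$ below is a local and relative form of a category used in \cite{KS}. The codimension $2$ argument is adapted from (\cite{Be}, 1.4), where it is applied to global forms. Our symbol is a local variant of Deligne's pairing (\cite{SGA4}, XVIII 1.3). The object $\theta$ is a geometric Weil index; residue forms were related to $\eps$-factors in \cite{Ta3}.

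\subsection{}\label{1.10}
Section \ref{s2} collects descent statements and recalls facts on nearby cycles. Sections \ref{s3} and \ref{s4} construct the determinant and the symbol. Theorems \ref{1.4}, \ref{1.5} and \ref{1.6} are proved in Sections \ref{s5}, \ref{s6} and \ref{s7}. Section \ref{s8} contains the comparison with \cite{Gu} and the two counterexamples.

\subsection{Conventions and notation}\label{1.11}
A \emph{test scheme} is a strictly local base. Morphisms of test schemes need not be local. A \emph{germ} $\X$ over a test scheme $S$ is the strict localization of a curve at a closed point $x$ of its closed fiber. The germ of $\A^1_S$ at $a$ is denoted by $\A_a$.

A closed subset of $\X$ is \emph{small} if it is finite over $S$, that is, if it meets the closed fiber at most in $x$. A \emph{meromorphic} function or form is one defined outside a small subset. It is \emph{invertible} if it is a generator outside a small subset, and we then write $v(\cdot)$ for its order on the geometric closed fiber.

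Let $\varphi:T\to S$ be a morphism of test schemes, and let $t$ be the closed point of $T$. Each closed point $y$ of $\X\times_St$ defines a germ $\X_y$ over $T$, with a map to $\X$. The schemes $\X\times_St$ are irreducible limits of smooth affine curves. We freely use the invariance of \'etale sheaves under universal homeomorphisms.

\section{Preliminaries}\label{s2}

\subsection{}\label{2.1}
Over a test scheme $S$, Kummer sheaves are the finite $\Lambda$-modules with a continuous action of $\varprojlim\mu_e(S)$, where $e$ runs over the integers invertible on $S$. A local morphism of test schemes therefore induces an equivalence on Kummer sheaves.

By the relative Abhyankar lemma (\cite{SGA1}, XIII 5.5), restriction identifies Kummer sheaves with the local systems on $\A_0\setminus\{x=0\}$ which are tame on all geometric fibers. Consequently, for a fiberwise tame local system on the complement of a section of a curve, the extensions $j_!$ and $Rj_*$ are ULA and commute with base change.

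\begin{lem}\label{2.2}
Let $S$ be a base. The functor from $\G(S)$ to compatible families of objects over the test schemes above $S$ is fully faithful. A family lies in its essential image if, at each point of $S$, the Galois group of the residue field acts continuously.
\end{lem}

Indeed, a section of a finite \'etale $S$-scheme amounts to a family of points of its geometric fibers which is compatible with Galois actions and specializations. This gives full faithfulness, and shows that degrees and types glue. It remains to glue lines.

If $S$ is normal and connected, the continuous character at the generic point is trivial on all inertia groups, because the family is defined on all strict localizations. It thus defines a line on $S$, which induces the given family. In general, the normalization of $S$ is finite over $S$. The line just obtained on it carries a descent datum by full faithfulness, and this datum is effective (\cite{SGA1}, IX 4.7).

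Whenever we use this lemma, continuity holds for the same reason. Over a field, the finitely many points and functions involved become rational after a finite extension, and the construction can then be performed with henselizations in place of strict localizations.

\begin{lem}\label{2.3}
\begin{itemize}
\item[(a)] Let $M\to S$ be smooth of finite type, with non empty geometrically connected fibers. Then $\G(S)\to\G(M)$ is fully faithful. An object $(n,\Lc)$ is in its essential image if the fiber $1^*\Lc$ is constant on the geometric fibers of $M$.
\item[(b)] Let $W$ be a vector bundle over $S$, and let $W^\circ$ be a $\Gm$-stable open subset whose complement has codimension at least $2$ in each fiber. Let $(n,\Lc)$ be an object of $\G(W^\circ)$. Assume that for each geometric point $w$ of $W^\circ$, the pullback of $1^*\Lc$ by $\lambda\mapsto\lambda w$ is tame on $\Gm$. Then $(n,\Lc)$ descends to $S$.
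\end{itemize}
\end{lem}

For (a), sections over $M$ of a finite \'etale $S$-scheme are constant on the fibers, hence descend. A finite \'etale cover of $M$ which is trivial on geometric fibers is trivial \'etale locally on $S$. To see this, choose a section of $M$ and lift it to the cover in all possible ways. For each lift, the union of the connected components of fibers which it meets is open (\cite{EGA}, 15.6.5), and maps isomorphically to $M$.

For (b), we may assume by (a) that $S$ is a geometric point. By purity, $1^*\Lc$ extends to a line on $W$. Pull it back by $(\lambda,w)\mapsto\lambda w$ to $\A^1\times W^\circ$. On each fiber $\A^1$ the result is lisse and tame at infinity, hence constant. By (a), its restrictions to $\lambda=1$ and $\lambda=0$ are isomorphic, and the latter is constant.

\subsection{}\label{2.4}
For a complex $K$ on a strictly local scheme with closed point $y$, let $K^\red$ be the cone of $K_y\to K$, where $K_y$ is viewed as a constant complex. This is a functor, left adjoint to the inclusion of the complexes with zero stalk at $y$.

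Let $h:Y\to B$ be a morphism of finite type of bases. Let $K\in D_{\mathrm{ctf}}(Y,\Lambda)$ be ULA over $B$ outside a closed subset $C$ which is quasi-finite over $B$. For a geometric point $y$ of $Y$, let $\Psi_y(K)$ be the derived direct image of $K$ by $Y_{(y)}\to B_{(h(y))}$. We use the following facts (\cite{Or}, 6.1; \cite{Sa17}, Prop.~2.8; \cite{Il17}, Th.~2.3).
\begin{itemize}
\item[(a)] The complex $\Psi_y(K)$ is constructible, and nearby cycles commute with any base change on $B$.
\item[(b)] For a geometric point $c$ of $B_{(h(y))}$, restriction gives
$$(\Psi_y(K)|_{B_{(c)}})^\red\cong\bigoplus_z\Psi_z(K)^\red,$$
where $z$ runs over the points of $C\times_YY_{(y)}$ above $c$.
\item[(c)] The formation of $\Psi$ commutes with external products over a common base. In particular, external products of ULA complexes are ULA.
\item[(d)] If $h$ is proper, then $(Rh_*K|_{B_{(b)}})^\red\cong\bigoplus_{z\in C_b}\Psi_z(K)^\red$ by proper base change. Thus $K$ is ULA if $Rh_*K=0$.
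\end{itemize}
We also use the theorem of Deligne and Laumon (\cite{La81}, 2.1.1; \cite{Sa17}, Prop.~2.16). For a local system on the complement of a small subset of a germ, the Swan conductors on the fibers are bounded. For a ULA complex which is lisse outside a small subset, the sum of the conductors over a geometric fiber of the germ does not depend on the fiber.

\section{Determinants for local convolution}\label{s3}

\subsection{}\label{3.1}
Let $S$ be a test scheme. Let $\cD_a(S)$ be the category of objects $K$ of $D^b_c(\A_a,\Lambda)$ which are ULA over $S$, are lisse outside a small subset, and satisfy $K_a=0$. Let $\cD(S)$ be the direct sum of these categories over the closed points $a$ of the closed fiber. Let $\cA(S)$ be the full subcategory of objects $\F[1]$ with $\F$ a sheaf. Such an object is \emph{flat} if $\F$ is flat over $\Lambda$.

For a morphism $\varphi:T\to S$ of test schemes, we define $\varphi^\natural:\cD(S)\to\cD(T)$ by
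$$\varphi^\natural K=\bigoplus_y\bigl(K|_{(\A_a)_y}\bigr)^\red,$$
with $y$ as in \ref{1.11}. Almost all terms vanish, and these functors compose.

\begin{lem}\label{3.2}
The category $\cD(S)$ is stable under the usual truncations, so that $\cA(S)$ is abelian. The functors $\varphi^\natural$ commute with truncations, and restriction to the closed fiber is conservative.
\end{lem}

Indeed, let $K$ be in $\cD_a(S)$, with cohomology sheaves $\cH^j$, and let $B$ be a geometric fiber of $\A_a$. We have $R\Gamma(B,K)=K_a=0$. Since $B$ has cohomological dimension at most $1$, it follows that $R\Gamma(B,\cH^j)=0$ for all $j$. In particular $\cH^j|_B$ has no non zero section with finite support.

Now consider any germ $(\A_a)_y$. The stalk $\cH^j_y$ injects into the stalk at the generic point $\xi$ of the closed fiber of this germ. The generic points of all its fibers specialize to $\xi$, where $\cH^j$ is lisse. Hence the map $\cH^j_y\to\cH^j$ is injective at every point of the germ. This shows that $\varphi^\natural$ commutes with truncations.

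For a geometric fiber $B'$ of $(\A_a)_y$, the local acyclicity of $K$ gives exact sequences
$$0\to H^1(B',\cH^{j-1})\to\cH^j_y\to H^0(B',\cH^j)\to0.$$
The surjection is injective by the above, so each $\cH^j$ is ULA. Finally, if $K$ vanishes on the closed fiber, then $\cH^j$ has finite support on every fiber, hence is zero.

For a flat object $K=\F[1]$, let $n(K)$ be the sum of the generic rank and the Swan conductor of $\F$ on the geometric closed fiber, summed over $a$. The functors $\varphi^\natural$ preserve flatness, and $n(\varphi^\natural K)=n(K)$ by \ref{2.4}.

\subsection{}\label{3.3}
Let $K_i\in\cD_{a_i}(S)$, for $1\le i\le m$, be of finite tor-dimension and lisse outside small subsets $Z_i$. Their external product is ULA for the sum map $\A^m_S\to\A^1_S$ outside $\prod_iZ_i$. Indeed, where $K_1$ is lisse, one may replace the first coordinate by the sum. We set
$$K_1*\dots*K_m=\Psi_{(a_1,\dots,a_m)}(K_1\boxtimes\dots\boxtimes K_m).$$
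This complex has zero closed stalk. By \ref{2.4}(b) it is lisse outside the image of $\prod_iZ_i$. The same definition applied to a constant factor gives a constant complex, so $(\cdot)^\red$ commutes with $*$. By \ref{2.4}(a),(b), we therefore have
\begin{equation}\label{3.3.1}
\varphi^\natural(K_1*\dots*K_m)\cong\varphi^\natural K_1*\dots*\varphi^\natural K_m.
\end{equation}
The cohomology of the convolution on a geometric fiber of its germ is the cohomology of $\boxtimes_iK_i$ on a Milnor fiber over $S$, which vanishes. By \eqref{3.3.1} the same holds for every $\varphi^\natural(K_1*\dots*K_m)$, and this means that the convolution is ULA.

By \ref{2.4}(c), we obtain a symmetric monoidal structure. Its unit is the object $\delta_0^\red=j_!\Lambda[1]$, where $\delta_0$ is the constant sheaf on the zero section. The functors $\varphi^\natural$ are symmetric monoidal, transitively in $\varphi$, since all these isomorphisms are induced by restriction maps.

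\begin{prop}\label{3.4}
Flat objects of $\cA(S)$ are stable under convolution. Any finite set of them lies in a full subcategory of $\cA(S)$, stable under sums, subquotients and convolution of flat objects, which admits a functor $w$ to finite modules over a finite \'etale local $\Lambda$-algebra such that:
\begin{enumerate}
\item $w$ is exact, faithful and $\Lambda$-linear, and is symmetric monoidal on flat objects;
\item $K$ is flat if and only if $w(K)$ is free, and its rank is then $n(K)$.
\end{enumerate}
\end{prop}

The flatness criterion follows from (1), since $w$ commutes with $\mathrm{Tor}_1(-,\kappa)$. By Lemma \ref{3.2}, it suffices to treat the geometric closed fiber, so let $S=\Spec(k)$ with $k$ algebraically closed.

Assume first that $k$ has characteristic $p>0$. Enlarge $\Lambda$ so that a non trivial $\psi$ exists. For $K\in\cD_a(k)$, let $w(K)$ be the stalk at $(a,\infty)$ of the nearby cycles of $K\otimes\Lc_\psi(xy)$, relative to the projection to the $y$-line. This is Laumon's local Fourier transform. The Milnor fiber is an irreducible limit of affine curves, and it contains a point at which $K$ vanishes. Hence $w$ sends $\cA(k)$ to modules in degree $0$, and is exact.

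For $\overline{\mathbb{Q}}_\ell$-coefficients, the dimension of $w(K)$ is the rank plus the Swan conductor (\cite{La87}, 2.4.3(i)). The same follows for $\overline{\mathbb{F}}_\ell$-coefficients, because the decomposition map of a finite group is surjective (\cite{Se}, Th.~33). By d\'evissage it holds for lengths over $\Lambda$. Thus $w$ is faithful and has the stated rank.

By \ref{2.4}(a) and the projection formula, $w(K_1*\dots*K_m)$ is a stalk of the nearby cycles of $\boxtimes_i(K_i\otimes\Lc_\psi(x_iy))$. Gabber's K\"unneth formula (\cite{Il94}, 4.7) identifies it with $\bigotimes_iw(K_i)$, associatively and symmetrically. If the $K_i$ are flat, this is a free module in degree $0$, so their convolution is a flat object of $\cA(k)$.

Assume now that $k$ has characteristic $0$. Translating all components to the origin is an exact faithful monoidal functor, so we may work at $0$. Choose a prime $p\ne\ell$ not dividing the orders of monodromy of the given objects, and a morphism from $\Spec(k)$ to the strict localization $S_p$ of $\Spec(\mathbb{Z})$ at $p$. An object of $\cA(S_p)$ which is lisse off the zero section is Kummer there by Abhyankar's lemma. It is extended by zero, since its cohomology on the fibers vanishes. These objects are stable under convolution of flat objects. Pullback to $k$ identifies them, monoidally, with the objects at $0$ whose monodromy has order prime to $p$. We conclude by the first case, applied to $S_p$.

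\begin{prop}\label{3.5}
Let $K$ be flat and let $n=n(K)$. Let $\bigwedge^nK$ be the image of the antisymmetrizer $\sum_\sigma\mathrm{sgn}(\sigma)\sigma$ on $K^{*n}$. After a finite radicial surjective base change, $\bigwedge^nK$ is a translate of $j_!\Lc[1]$, for a Kummer line $\Lc$.
\end{prop}

Indeed, over any commutative ring, the image of the antisymmetrizer on the $n$-th tensor power of a free module is its $n$-th exterior power. By Proposition \ref{3.4}, the object $\bigwedge^nK=\F[1]$ is therefore flat, with $n(\bigwedge^nK)=1$.

This number is preserved by the functors $\varphi^\natural$. So $\F$ has generic rank $1$ and has exactly one singular point on each geometric fiber, where it is tame with zero stalk. By the conservativity in Lemma \ref{3.2}, $\F$ is lisse near any point at which its restriction to the fiber is lisse. Its singular locus is thus finite, radicial and surjective over $S$. After base change to this locus it becomes a section, and \ref{2.1} applies.

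\subsection{}\label{3.6}
The same argument shows that the objects $j_!\Lc[1]$, for Kummer lines $\Lc$, are stable under convolution. We set
$$(n,\Lc)\otimes(n',\Lc')=(n+n',\Lc*\Lc'),$$
and we multiply the commutativity constraint by $(-1)^{nn'}$. Applying $w$ shows that this constraint acts on $(n,\Lc)^{\otimes2}$ by $(-1)^n$. Lemma \ref{2.2} extends the product to $\G(S)$ for any base $S$.

A homothety $[\lambda]$ is an automorphism of the additive group, so $[\lambda]_*$ commutes with convolution. If $\Lc$ has type $\chi$, then
\begin{equation}\label{3.6.1}
[\lambda]_*\Lc\cong\Lc\otimes\K_\chi(\lambda)^{-1}.
\end{equation}
Letting $\lambda$ vary in $\Gm$, we see that the type is multiplicative. Objects of trivial type are tensor products of the unit by graded lines. Hence $\G(S)$ is a Picard groupoid.

\subsection{}\label{3.7}
With the notation of Proposition \ref{3.5}, we set $\Det K=(n,\Lc)$. This commutes with $\varphi^\natural$, with homotheties and with extension of $\Lambda$.

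Let $0\to K'\to K\to K''\to0$ be an exact sequence of flat objects. There are natural maps from $K'^{*n'}*K^{*n''}$ to $\bigwedge^nK$ and to $\bigwedge^{n'}K'*\bigwedge^{n''}K''$. They are surjective with the same kernel, as one sees by applying $w$. Since translations commute with convolution, we obtain
$$\Det K\cong\Det K'\otimes\Det K''.$$
The associativity and commutativity axioms hold because they hold after applying $w$. Thus $\Det$ is a determinant functor. For the same reason, if $N$ is a free module, an element $u$ of $\mathrm{GL}(N)$ acts on $\Det(K\otimes N)$ by $\det(u)^{n(K)}$.

\subsection{}\label{3.8}
We will consider various kinds of data $d$ on germs, some of which are declared \emph{regular}. Each datum will be regular outside a small subset. A \emph{factorization rule} assigns functorially to each datum over a test scheme $S$ an object $e(d)$ of $\G(S)$, trivialized if $d$ is regular, together with isomorphisms
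$$\varphi^*e(d)\cong\bigotimes_ye(d|_{\X_y})$$
which are transitive in $\varphi$ and respect the trivializations.

Let $d$ be a datum on a curve over any base $S$, regular outside a closed subset $Z$ finite over $S$. For a test scheme $T$ over $S$, with closed point $t$, the scheme $Z_T$ is the disjoint union of its localizations at the points of $Z_t$. The objects $\bigotimes_{z\in Z_t}e(d_z)$ thus form a compatible family. By Lemma \ref{2.2} they define an object $e_Z(d)$ of $\G(S)$. By construction, it commutes with base change and satisfies \ref{1.4}$(i)$.

\section{The local symbol}\label{s4}

We consider pairs $(L,g)$, where $L$ is a line on the complement of a small subset of a germ and $g$ is an invertible meromorphic function. A pair is regular if $L$ is lisse on the germ and $g$ is a unit. Norms of lines along finite flat morphisms are those of (\cite{SGA4}, XVII 6.3).

\begin{prop}\label{4.1}
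There is a factorization rule $\langle L,g\rangle$, with values in lines of degree $0$ and multiplicative in $L$ and in $g$, such that:
\begin{itemize}
\item[(a)] a scalar automorphism $c$ of $L$ acts by $c^{v(g)}$, and $\langle L,g\rangle\cong L_x^{\otimes v(g)}$ if $L$ is lisse;
\item[(b)] $\langle L',\pi^*g\rangle\cong\langle\Nm_\pi L',g\rangle$ for a finite morphism $\pi$ of germs;
\item[(c)] over a geometric point, $\lambda\mapsto\langle L,\lambda g\rangle$ is a Kummer line, whose type is the inverse of the tame part of the monodromy of $L$.
\end{itemize}
\end{prop}

For a function $g$ with $v(g)>0$, let $N_g(\lambda)$ denote the norm of $L$ along the divisor $g+\lambda=0$. In other words, $N_g=\Nm_{-g}L$.

\begin{lem}\label{4.2}
Let $k$ be a perfect field and let $L$ be a line on $\Spec k((u))$. If $v(g)>\sw(L)$, then $N_g$ is tame. In positive characteristic, the fiber at $1$ of the corresponding Kummer line has the Galois character $\langle\chi_L\rangle(g)$ of \emph{(\cite{Gu}, Section 7)}.
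\end{lem}

There is nothing to prove in characteristic $0$. Otherwise let $e=v(g)$, and let $J$ be the $k$-group scheme $k((u))^\times/(1+u^ek[[u]])$. By local geometric class field theory (\cite{Gu}, Th.~5.26), $L$ is the pullback of a multiplicative line $\chi_L$ on $J$ by the map $t\mapsto1-tu^{-1}$. By definition, $\langle\chi_L\rangle(g)$ is the character of the fiber of $\chi_L$ at $g^{-1}$.

Write $g+\lambda=Q_\lambda U_\lambda$ in $k[[\lambda,u]]$, with $U_\lambda$ a unit and $Q_\lambda$ a Weierstrass polynomial with roots $t_i$. Then $N_g(\lambda)$ is the fiber of $\chi_L$ at the $k((\lambda))$-point
$$\prod_i(1-t_iu^{-1})=Q_\lambda u^{-e}=\lambda\cdot U_\lambda^{-1}u^{-e}$$
of $J$. The restriction of $\chi_L$ to the subgroup $\Gm$ is a standard Kummer sheaf. The factor $U_\lambda^{-1}u^{-e}$ is a $k[[\lambda]]$-point which specializes to $g^{-1}$. Both assertions follow.

\subsection{}\label{4.3}
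We now prove Proposition \ref{4.1}. Let $L$ be defined outside $Z$. A function $g$ on the germ is \emph{deep} if $0<v(g)<\infty$, and if $v_z(g)>\sw_z(L)$ at each point $z$ of each geometric fiber of $Z$. Swan conductors are bounded, so every invertible meromorphic function is a quotient of two deep ones.

If $g$ is deep, then $N_g$ is a line on $\A_0\setminus\{\lambda=0\}$. It is Kummer by Lemma \ref{4.2} and \ref{2.1}. We define $\langle L,g\rangle$ to be its fiber at $1$.

Let $g_1,\dots,g_m$ be deep. Consider the function
$$G=g_1\cdots g_m+\sum_Ic_I\prod_{i\in I}g_i,$$
where $I$ runs over the non empty proper subsets of $\{1,\dots,m\}$. It is deep over the strict localization at the origin of the affine $S$-space with coordinates $c_I$. By \ref{2.1}, $N_G$ is canonically the pullback of $N_{g_1\cdots g_m}$. The substitution $c_I=\prod_{i\notin I}\lambda_i$, $\lambda=\lambda_1\cdots\lambda_m$ turns $G+\lambda$ into $\prod_i(g_i+\lambda_i)$. We obtain
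$$N_{g_1\cdots g_m}(\lambda_1\cdots\lambda_m)\cong N_{g_1}(\lambda_1)\otimes\dots\otimes N_{g_m}(\lambda_m)$$
on the complement of the coordinate hyperplanes in the strict localization of $\A^m_S$. Kummer coverings of $\mathbb{G}_{m,S}^m$ remain connected over this scheme. The isomorphism thus extends uniquely to $\mathbb{G}_{m,S}^m$, and we evaluate it at $(1,\dots,1)$.

The resulting product is symmetric by construction. It is associative, because the families used for either bracketing of three factors are subfamilies of the one for $m=3$. The pairs formed by a deep $g$ and a generator of $\langle L,g\rangle$ therefore form a cancellative commutative semigroup. Its group completion is an extension of the group of invertible meromorphic functions by $\Lambda^\times$. This defines $\langle L,g\rangle$ for all $g$, independently of $Z$.

After base change by $\varphi$ and localization at $\lambda=0$, the divisor $g+\lambda=0$ splits according to the zeros $y$ of $g$, and $g$ is deep at each of them. This gives the factorization isomorphisms for deep $g$. The divisor $G+\lambda=0$ splits in the same way, so they are multiplicative and extend to all $g$.

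Multiplicativity in $L$, (a) and (b) are properties of norms. For (c) we may take $g$ deep, and then $\langle L,\lambda g\rangle=N_g(\lambda^{-1})$. The type of $N_g$ is the tame part of the monodromy of $L$, since the norm of a uniformizer is a uniformizer.

\begin{prop}\label{4.4}
Let $X$ be proper over $S$, and let $(L,g)$ be regular outside $Z$. Then $\langle L,g\rangle_Z$ has a canonical trivialization, compatible with base change, with products in $L$ and in $g$, and with norms.
\end{prop}

Indeed, we may assume that $S$ is a test scheme. Let $W$ be the space of formal linear combinations of finitely many meromorphic functions on $X$, including $1$, $g$ and a finite morphism to $\PP^1_S$. Let $W^\circ$ be the locus where the combination $g_w$ vanishes identically on no component of the fiber. Its complement has codimension at least $2$ in each fiber.

By \ref{3.8}, the product of the symbols $\langle L,g_w\rangle$ over all points is a line on $W^\circ$. By \ref{4.1}(c) and Lemma \ref{2.3}(b) it descends to $S$, and it is trivialized at $g_w=1$. The compatibilities hold for the function $1$, hence everywhere by Lemma \ref{2.3}(a).

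\section{Local $\eps$-factors}\label{s5}

\subsection{}\label{5.1}
Let $P$ be a perverse family on a germ $\X$, and let $\omega$ be an invertible meromorphic form. A function $f$ on $\X$ is \emph{separating} if $df$ is non zero on the closed fiber. The morphism $f:\X\to\A_{f(x)}$ is then finite, and \'etale outside a small subset. We set
$$\Phi(P,f)=(f_*P)^\red.$$
On the closed fiber this is the extension by zero of the vanishing cycles of a perverse sheaf, also after reduction to $\kappa$. By Lemma \ref{3.2} it is a flat object of $\cA(S)$, exact in $P$. The conductor formula for a finite extension gives $n(\Phi(P,f))=a_x(P)+rv(df)$. Since $f$ is finite, we have $\varphi^\natural\Phi(P,f)=\bigoplus_y\Phi(P|_{\X_y},f)$. We define
\begin{equation}\label{5.1.1}
\eps(P,\omega;f)=\bigl(\Det\Phi(P,f)\,/\,\Det\Phi(\Lambda^r[1],f)\bigr)\otimes\langle\det F,\omega/df\rangle.
\end{equation}
If $P$ is lisse, a basis of $F_x$ trivializes this object. A change of basis $u$ changes the trivialization by $\det(u)^{v(df)}\det(u)^{v(\omega/df)}$, by \ref{3.7} and \ref{4.1}(a). Hence in this case
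\begin{equation}\label{5.1.2}
\eps(P,\omega;f)\cong(\det F_x)^{\otimes v(\omega)}.
\end{equation}
We declare $(P,\omega,f)$ to be regular when $P$ is lisse and $\omega$ is a generator, \emph{whether or not $f$ is \'etale}. By \eqref{5.1.2}, formula \eqref{5.1.1} is a factorization rule for this notion of regularity.

\begin{prop}\label{5.2}
The object $\eps(P,\omega;f)$ is independent of $f$, up to canonical and transitive isomorphisms which respect the factorization structure.
\end{prop}

Indeed, spread out the data to a quadruple $(X,Z,P,\omega)$ in which $Z$ is local with closed point $x$, and choose an \'etale coordinate $t$. Let $W$ be the space of formal linear combinations of $t,t^2,t^3$ and of any finite set of separating functions. Let $W^\circ$ be the set of $w$ such that $df_w$ vanishes identically near no point of the fiber of $Z$. It is open, by semicontinuity of fiber dimension and finiteness of $Z$. In each geometric fiber, its complement is a finite union of linear subspaces. These have codimension at least $2$, because $dt$ is linearly independent of $2t\,dt$ or of $3t^2dt$.

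The datum $(P,\omega,f_w)$ is defined near $Z\times_SW^\circ$ and is regular outside it. By \ref{3.8} it gives an object of $\G(W^\circ)$. We have $\Phi(P,\lambda f)=[\lambda]_*\Phi(P,f)$. By \eqref{3.6.1} and \ref{4.1}(c), our object is therefore tame along the orbits of $\Gm$. It descends to $S$ by Lemma \ref{2.3}(b).

The given separating functions are sections of $W^\circ$, so the corresponding objects are canonically identified. These identifications do not change when $W$ is enlarged. Moreover, by Lemma \ref{2.3}(a), any isomorphism between such objects which is defined for all $f$, compatibly with base change, is independent of $f$. This applies to \eqref{5.1.2} and to the factorization isomorphisms.

\subsection{}\label{5.3}
We now prove Theorem \ref{1.4}. Proposition \ref{5.2} provides a factorization rule $\eps(P,\omega)$, and \ref{3.8} provides objects $\eps_Z(P,\omega)$ satisfying $(i)$. Their degree is read off from \ref{5.1}. Their type follows from the constancy of $\lambda\mapsto\eps(P,\omega;\lambda t)$, by \eqref{3.6.1} and \ref{4.1}(c).

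It suffices to construct the other isomorphisms on a germ and for a given $f$, by the end of the last proof. For $(ii)$, use the additivity of $\Det\Phi$, the decomposition $\Lambda^r=\Lambda^{r'}\oplus\Lambda^{r''}$, and the isomorphism $\det F\cong\det F'\otimes\det F''$. The lisse case of $(iii)$ is \eqref{5.1.2}, and the other two cases follow by taking $f$ \'etale. Property $(iv)$ is the multiplicativity of the symbol. For $(v)$, choose a basis of $N$ and apply $(ii)$; a change of basis $u$ acts by $\det(u)^a$, by \ref{3.7} and \ref{4.1}(a).

For $(vi)$, we have $\Phi(\pi_*P',f)=\bigoplus_{x'}\Phi(P',f\pi)_{x'}$, where $x'$ runs over the points above $x$. The same holds for $\Lambda^r[1]$. Further, $\det\pi_*F'/\det\pi_*\Lambda^r\cong\Nm_\pi\det F'$, the isomorphism being defined by any local basis of $F'$. In the quotient on the right of $(vi)$, the two denominators from \eqref{5.1.1} are equal and cancel. By \ref{4.1}(b), what remains is $\bigotimes_{x'}\eps(P',\pi^*\omega;f\pi)_{x'}$. This isomorphism is transitive because direct images and norms are. Its compatibility with $(ii)$ is seen by choosing bases adapted to the exact sequence.

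\section{The product formula}\label{s6}

By Lemma \ref{2.2}, we may work over a test scheme $S$ and with connected curves.

\begin{prop}\label{6.1}
Let $Q$ be a perverse family on $\PP^1_S$ which vanishes on the zero section and is lisse near $\infty$, with stalk $V[1]$ there. Then $R=R\Gamma(\A^1_S,Q)$ is a free module in degree $0$, and there is a canonical isomorphism
$$\bigotimes_{z\ne\infty}\Det\Phi(Q,x)_z\cong\det V\otimes\det R,$$
where $x$ is the coordinate and determinants are graded by the rank. It is compatible with base change and with exact sequences.
\end{prop}

Indeed, purity at $\infty$ gives a triangle
\begin{equation}\label{6.1.1}
R\Gamma(\PP^1_S,Q)\to R\to V(-1),
\end{equation}
so $R$ is perfect and commutes with base change. By Artin's vanishing theorem, $R\otimes^L\kappa$ lies in degrees $-1$ and $0$. On a geometric fiber, the sheaf $\cH^{-1}(Q\otimes^L\kappa)$ has no punctual section and vanishes at $0$, so it has no non zero section on $\A^1$. Hence $R$ is free in degree $0$.

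Let $K$ be the cone of $R\to Q$ on $\A^1_S$. It fits into an exact sequence
\begin{equation}\label{6.1.2}
0\to Q\to K\to R[1]\to0
\end{equation}
of perverse families, and depends functorially and exactly on $Q$. Its cohomology on each geometric fiber is zero. This forces the punctual sheaf $\cH^0(K)$ to vanish, so $K=\F[1]$ with $\F$ flat. Near $\infty$, the sheaf $\F$ is an extension of $R$ by $V$. Let $e$ be a power of $\ell$ which kills $\Lambda$. By \ref{2.1}, $\F$ agrees on an \'etale neighbourhood of $\infty$ with a Kummer sheaf $M$, which is an extension of $R$ by $V$ and is trivialized by $x\mapsto x^e$.

Let $B=\A^1_S$, with coordinate $\mu$. Consider the sheaf $\F(x/\mu^e)$ on the locus $\mu\ne0$ of $\A^1_B$. Since $M(x/\mu^e)\cong M(x)$ canonically, it extends as a lisse sheaf across the locus $\mu=0$, $x\ne0$, with restriction $M$. Extend it by zero across $x=\mu=0$, and let $K'$ be the result, placed in degree $-1$.

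The complex $K'$ is lisse outside a closed subset finite over $B$, and it is ULA over $B$ outside $x=\mu=0$. On each geometric fiber it is tame at $\infty$ and has zero cohomology. Applying \ref{2.1} and \ref{2.4}(d) to its direct image on $\PP^1_B$, we find that $K'$ is ULA everywhere.

Let $S'$ be the strict localization of $B$ at the origin of its closed fiber. Then $K'$ defines a flat object of $\cA(S')$. The restriction of $\Det K'$ to $\mu=0$ is
$$\Det(j_!M[1])\cong\det V\otimes\det R.$$
Let $S''$ be the strict localization of $S'$ at the generic point of its closed fiber over $S$. All singular points of $K'$ specialize to the origin, and $K$ has the same vanishing cycles as $Q$. Hence the pullback of $\Det K'$ to $S''$ is
$$[\mu^e]_*\bigotimes_z\Det\Phi(Q,x)_z.$$
The groupoids $\G(S)$, $\G(S')$ and $\G(S'')$ are equivalent by \ref{2.1}, so these two objects are identified. They have trivial type, and homotheties act trivially on such objects, canonically and monoidally. This gives the required isomorphism. Replacing $\mu$ by a power shows that it does not depend on $e$. Each step commutes with base change and with exact sequences.

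\subsection{}\label{6.2}
For $X$ proper, we set
$$\Delta(X,P)=\eps_Z(P,\omega)\,/\,\bigl(\det R\Gamma(X,P)/\det R\Gamma(X,\Lambda^r[1])\bigr).$$
It is independent of $\omega$ by Proposition \ref{4.4}, and it is additive in $P$. It has obvious trivializations for constant $P$ and for $P=i_*N$. Our aim is to trivialize it in general.

Let $Q$ be a perverse family on $\PP^1_S$ which is lisse near $0$ and $\infty$. Apply Proposition \ref{6.1} to the middle term of the exact sequence
$$0\to i_{0*}F_0\to j_!j^*Q\to Q\to0,$$
where $j$ is the complement of the zero section. Using \eqref{6.1.1} and cancelling $\det F_0$, we obtain
$$\bigotimes_{z\ne\infty}\eps(Q,dx)_z\cong\det V\otimes\det V(-1)\otimes\det R\Gamma(\PP^1,Q).$$
Divide this by the same isomorphism for $\Lambda^r[1]$. Since $dx$ has a double pole at $\infty$, formula \eqref{5.1.2} turns the result into a trivialization $\tau(Q)$ of $\Delta(\PP^1,Q)$.

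For arbitrary $Q$, the coordinates in which $Q$ is lisse near $0$ and $\infty$ form an open subset of $\mathrm{PGL}_{2,S}$ with non empty fibers. By Lemma \ref{2.3}(a), $\tau(Q)$ is thus defined for all $Q$, independently of the coordinate. It is additive and commutes with base change.

It is the obvious trivialization for constant $Q$, by construction. The same holds for $Q=i_*N$, supported on a section $z$ of $\Gm$. In that case $R=N$, and $K'$ is the extension by zero of $N[1]$ from the complement of $x=\mu^ez$.

\begin{lem}\label{6.3}
Let $k$ be algebraically closed. Let $c$ be a $\Lambda^\times$-valued function on isomorphism classes of perverse families on $\PP^1_k$. Assume that $c$ is multiplicative in exact sequences, constant in perverse families over $\A^1_k$, and equal to $1$ on constant and on punctual objects. Then $c=1$.
\end{lem}

Indeed, given $Q$, choose the coordinate so that $Q$ is lisse at $0$ and $\infty$. Replacing the stalks at these two points by zero does not change $c(Q)$. We use the notation of \ref{6.1}, with all objects extended by zero at $\infty$. By \eqref{6.1.2} we have $c(Q)=c(K)$. By \ref{2.1}, $K'$ is a perverse family on $\PP^1\times\A^1$. Its fibers at $1$ and $0$ are $K$ and $j_!M[1]$. The latter is an extension of extensions by zero of constant objects, so $c(K)=1$.

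\subsection{}\label{6.4}
We now prove Theorem \ref{1.5}. Choose a finite morphism $f:X\to\PP^1_S$ which is generically \'etale on each fiber. By \ref{1.4}$(vi)$ we have
$$\Delta(X,P)\cong\Delta(\PP^1,f_*P)/\Delta(\PP^1,f_*\Lambda^r[1]),$$
so $\tau$ induces a trivialization $\tau_f(P)$. It is additive, commutes with base change, and is the obvious one on constant and punctual objects.

To prove independence of $f$, we may assume that $S$ is a geometric point. For a separable map $g:\PP^1\to\PP^1$, Lemma \ref{6.3} applied to $\tau_g/\tau$ shows that $\tau_g=\tau$. By transitivity of $(vi)$, we get $\tau_{gf}=\tau_f$. It therefore suffices to compare two maps of the same large degree $d$.

Separable maps of large degree $d$ are given by pairs of sections of line bundles. They are thus parametrized by an open subset of a vector bundle over $\mathrm{Pic}^d(X)$, which is connected. Hence $\tau_f$ is independent of $f$.

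Compatibility with $(vi)$ follows by using $f\pi$ on $X'$. Uniqueness reduces to $\PP^1$ by $(vi)$, and then follows from Lemma \ref{6.3}.

\section{The $\eps$-factor of the constant sheaf}\label{s7}

In this section $2$ is invertible on all bases.

\subsection{}\label{7.1}
Let $(V,q)$ be a non degenerate quadratic space of rank $n$ over a test scheme. We apply \ref{2.4} to the morphism $q:V\to\A^1$, and we set
$$\gamma(V)=\bigl(n,\Psi_0(\Lambda[n])^\red\bigr).$$
For $q=x^2$ this is $\Det\Phi(\Lambda[1],x^2)$. Every $V$ is a sum of such lines, so $\gamma(V)$ lies in $\G(S)$ by \ref{2.4}(c). For the same reason $\gamma$ is a symmetric monoidal functor: the Koszul sign coming from the shifts is the sign introduced in \ref{3.6}.

Let $H$ be the hyperbolic plane, and let $\mathfrak{h}=\gamma(H)$. Let $N\subset V$ be an isotropic direct summand of rank $m$. Consider the isometries $V\cong N^\perp/N\oplus H^m$ which send $N$ to the standard isotropic summand and induce the identity on $N^\perp/N$. They form a torsor under an extension of $\mathrm{GL}_m$ by a smooth connected unipotent group. By Lemma \ref{2.3}(a), they all induce the same isomorphism
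\begin{equation}\label{7.1.1}
\gamma(V)\cong\gamma(N^\perp/N)\otimes\mathfrak{h}^{\otimes m}.
\end{equation}
In particular \eqref{7.1.1} is transitive in $N$ and compatible with orthogonal sums.

\subsection{}\label{7.2}
Let $\omega$ be an invertible meromorphic form on a germ. Choose a function $h$, non zero on the closed fiber, such that $h\omega$ has no pole. The $\Ow_S$-module
$$V_h=h^{-1}\Omega^1/h\omega\Ow$$
is free of rank $v(\omega)+2v(h)$. The form $q(\alpha)=2\,\mathrm{Res}(\alpha^2/\omega)$ on it is non degenerate, by residue duality. We set
$$\theta(\omega)=\gamma(V_h)/\mathfrak{h}^{\otimes v(h)}.$$
The space $V_h$ is the reduction of $V_{hh'}$ along the isotropic summand $h\omega\Ow/hh'\omega\Ow$, of rank $v(h')$. By \eqref{7.1.1}, $\theta(\omega)$ is independent of $h$.

After a base change $\varphi$, the space $V_h$ is the orthogonal sum of the corresponding spaces at the points $y$. Thus $\theta$ is a factorization rule, of degree $v(\omega)$. Scaling $\omega$ scales $q$, so $\theta$ is tame along the orbits of $\Gm$ by \eqref{3.6.1}.

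\begin{lem}\label{7.3}
There is a canonical isomorphism $\theta(df)\cong\Det\Phi(\Lambda[1],f)$ of factorization rules on separating functions.
\end{lem}

Both sides are trivial if $f$ is \'etale. If $v(df)=1$, then $f=c+t^2$ for a coordinate $t$ which is unique up to sign. We then have $V_1=\Ow_S\,dt$ and $q(x\,dt)=x^2$. The identification $x=t$ does not depend on the sign, and gives the isomorphism.

In general, deform $f$ by linear combinations of a finite set of functions containing $t$ and $t^2$, where $t$ is an \'etale coordinate. Let $S'$ be the strict localization of the parameter space at the origin. Let $U\subset S'$ be the open subset over which all critical points are simple. A degenerate critical point at a given place imposes two independent linear conditions, so $U$ contains the generic point of the closed fiber of $S'\to S$. The fibers of $S'\to S$ are irreducible, and their generic points specialize to that point. Hence $U$ is connected.

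The first case and factorization give an isomorphism over $U$. Both objects are defined over the test scheme $S'$, so it extends uniquely to $S'$, and we restrict it to the origin. By this uniqueness, the result does not depend on the deformation and commutes with factorization.

\subsection{}\label{7.4}
We now prove the local part of Theorem \ref{1.6}. By Lemma \ref{7.3},
$$\E(P,\omega)\cong\Det\Phi(P,f)\otimes\langle\det F,\omega/df\rangle\otimes\bigl(\theta(\omega)/\theta(df)\bigr)^{\otimes r}.$$
The first factor is a determinant functor. Exchanging two summands of ranks $r'$ and $r''$ introduces the sign $(-1)^{r'r''v(\omega/df)}$ in each of the other two factors. These signs cancel, so $\E$ is a determinant functor, and
\begin{equation}\label{7.4.1}
\E(P,df)\cong\Det\Phi(P,f)
\end{equation}
as determinant functors.

Let $\rho(\omega)$ be the quotient of $\E(\pi_*P',\omega)$ by $\bigotimes_{x'}\E(P',\pi^*\omega)_{x'}$. Where $\pi$ is \'etale, $\pi_*P'$ is the direct sum over the sheets. Additivity then trivializes $\rho(\omega)$ for every $\omega$, independently of the order of the sheets. Thus $\rho$ is a factorization rule which is regular wherever $\pi$ is \'etale.

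We apply the proof of Proposition \ref{5.2} to a space of linear combinations of meromorphic forms containing $dt$ and $t\,dt$. It shows that $\rho(\omega)$ is canonically independent of $\omega$. For $\omega=df$, it is trivialized by \eqref{7.4.1}, and this trivialization does not depend on $f$ by Lemma \ref{2.3}(a). We obtain the induction isomorphism. Its transitivity and additivity may be checked for $\omega=df$, where they are clear.

\subsection{}\label{7.5}
It remains to trivialize $\Delta'(X,P)=\E_Z(P,\omega)/\det R\Gamma(X,P)$, for $X$ proper. This object is independent of $\omega$, by the argument of Proposition \ref{4.4}. Let $\delta=\Delta'(\PP^1,\Lambda[1])$, which has degree $0$. Theorem \ref{1.5} gives additive isomorphisms $\Delta'(\PP^1,Q)\cong\delta^{\otimes r}$. For $f$ as in \ref{6.4}, we obtain from \ref{7.4} an isomorphism
$$\sigma_f(P):\Delta'(X,P)\cong\Delta'(\PP^1,f_*P)\cong\delta^{\otimes r\deg f}.$$
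For a separable map $g:\PP^1\to\PP^1$ of degree $m$, let $u_m=\sigma_g(\Lambda[1]):\delta\cong\delta^{\otimes m}$. It depends only on $m$, since such maps form a connected family. Lemma \ref{6.3} gives $\sigma_g(Q)=u_m^{\otimes r}\circ\sigma_{\mathrm{id}}(Q)$ for all $Q$.

We trivialize $\delta$ in the unique way which makes $u_2=1$. The $u_m$ become elements of $\Lambda^\times$, and transitivity gives $u_{mm'}=u_{m'}^mu_m$. Hence $u_m=u_{2m}=u_m^2$, so that $u_m=1$ for all $m$.

Consequently $\sigma_{gf}=\sigma_f$, as trivializations of $\Delta'(X,P)$. As in \ref{6.4}, $\sigma_f$ is then independent of $f$ and compatible with induction. This completes the proof of Theorem \ref{1.6}.

\section{Comparison and counterexamples}\label{s8}

\subsection{}\label{8.1}
We prove Theorem \ref{1.7}. Let $\Lc$ be a Kummer line over $\overline{\mathbb{F}}_p$. Its Fourier transform $y\mapsto H^1_c(\Gm,\Lc\otimes\Lc_\psi(xy))$ is a Kummer line, whose fiber at $-1$ is $G_\psi(\Lc)$. By stationary phase (\cite{La87}, 2.3.3.1), its restriction to the punctured trait at $\infty$ is the local Fourier transform $w(j_!\Lc[1])$ of \ref{3.4}.

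The monoidal structure of $w$ commutes with inertia. It therefore extends to these Kummer lines, and we take the fiber at $-1$. The result is equivariant under automorphisms of $\overline{\mathbb{F}}_p$. Since $\G(T)=\G(\overline{\mathbb{F}}_p)$ for every test scheme $T$ of characteristic $p$, Lemma \ref{2.2} gives the first assertion.

For the second, both sides are additive and agree on punctual objects. They depend on $\omega$ in the same way, by Lemma \ref{4.2} and (\cite{Gu}, Def.~9.2). We may thus assume that $\omega=dt$ for a uniformizer $t$, and that $\F$ has zero closed stalk.

Write $\Det\Phi(P,t)=(n,\Lc)$. Since $w$ is exact, monoidal and Galois equivariant, we have $\det w(P)\cong w(j_!\Lc[1])$. By (\cite{Gu}, Th.~1.10), the character $\eps(T,\F,dt)$ depends only on the determinant of the local Fourier transform of $\F$. Hence it equals $\eps(T,j_!\Lc,dt)$. By (\cite{Gu}, Def.~9.2), the latter is the character of $H^1_c(\Gm,\Lc\otimes\Lc_\psi^{-1})$, as required.

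\subsection{}\label{8.2}
We prove Proposition \ref{1.8}(a). On $\PP^1_{\mathbb{Q}}$, let $P=j_!\K[1]$, where $\K$ is the quadratic Kummer sheaf, and let $\omega=d(x+x^{-1})$. We have $R\Gamma(\PP^1,P)=0$, so the product of the local factors must be $\Lambda(-1)$.

The factors at the simple zeros $1$ and $-1$ of $\omega$ are the trivial character and the character $\eta$ of $\mathbb{Q}(\sqrt{-1})$. The involution $x\mapsto x^{-1}$ preserves $P$ and $\omega$, so the factors at $0$ and $\infty$ are isomorphic. Thus $\chi_{\mathrm{cyc}}^{-1}\eta$ is the square of a character of $\mathrm{Gal}(\overline{\mathbb{Q}}/\mathbb{Q})^{\mathrm{ab}}=\widehat{\mathbb{Z}}^\times$. But it takes the value $-1$ on the involution whose component is $-1$ at $\ell$ and $1$ elsewhere. This is a contradiction.

\subsection{}\label{8.3}
We prove Proposition \ref{1.8}(b), working over $\overline{\mathbb{F}}_2$. Two forms with the same order at a point lie in a connected family. The degree of $\E$ is thus a constant $\alpha$ at simple zeros, and a constant $\beta$ at simple poles. The total degree on $\PP^1$ is $-2$. The form $dx/x$ gives $\beta=-1$. A form with one simple zero and three simple poles then gives $\alpha=1$.

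Let $S$ be the affine line with coordinate $b$. On $\A^1_S$, let $\omega=x(x+b)\,dx$, and let $Z$ be its zero locus. The involution $x\mapsto x+b$ preserves $\omega$. It therefore acts on $\E_Z(\Lambda[1],\omega)$ by an element of $\Lambda^\times$, which is constant on $S$. At $b=0$ the involution is the identity, so this element is $1$. At $b=1$ it exchanges two isomorphic factors of degree $1$, so this element is $-1$ by \ref{3.6}. Since $\ell$ is odd, this is a contradiction.

\begin{thebibliography}{SGA4}

\bibitem[Be]{Be} A. Beilinson, \emph{$\eps$-factors for the period determinants of curves}, Fields Inst. Commun. 56 (2009); arXiv:0903.2674.

\bibitem[De73]{De73} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349 (1973).

\bibitem[De74]{De74} P. Deligne, letter to J.-P. Serre (1974), appendix to S. Bloch and H. Esnault, Math. Ann. 321 (2001).

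\bibitem[De80]{De80} P. Deligne, seminar at the IH\'ES (1980), notes by L. Illusie; see also his later seminar as described in \cite{Be}.

\bibitem[EGA]{EGA} A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique} IV$_3$, Publ. Math. IH\'ES 28 (1966).

\bibitem[GL]{GL} O. Gabber and F. Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996).

\bibitem[Gu]{Gu} Q. Guignard, \emph{Geometric local $\eps$-factors}, arXiv:1902.06523.

\bibitem[HS]{HS} D. Hansen and P. Scholze, \emph{Relative perversity}, Comm. Amer. Math. Soc. 3 (2023).

\bibitem[Il94]{Il94} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

\bibitem[Il17]{Il17} L. Illusie, \emph{Around the Thom--Sebastiani theorem}, with an appendix by W. Zheng, Manuscripta Math. 152 (2017).

\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. 5 (2011).

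\bibitem[La81]{La81} G. Laumon, \emph{Semi-continuit\'e du conducteur de Swan (d'apr\`es P. Deligne)}, Ast\'erisque 82--83 (1981).

\bibitem[La87]{La87} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[Or]{Or} F. Orgogozo, \emph{Modifications et cycles proches sur une base g\'en\'erale}, Int. Math. Res. Not. (2006).

\bibitem[OR]{OR} F. Orgogozo and J. Riou, \emph{Cycle caract\'eristique sur une puissance sym\'etrique d'une courbe et d\'eterminant de la cohomologie \'etale}, Tunisian J. Math. 8 (2026).

\bibitem[Sa94]{Sa94} T. Saito, \emph{Jacobi sum Hecke characters, de Rham discriminant, and the determinant of $\ell$-adic cohomologies}, J. Algebraic Geom. 3 (1994).

\bibitem[Sa17]{Sa17} T. Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. 207 (2017).

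\bibitem[Se]{Se} J.-P. Serre, \emph{Linear representations of finite groups}, Springer (1977).

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224 (1971).

\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas} III, Lecture Notes in Math. 305 (1973).

\bibitem[Ta1]{Ta1} D. Takeuchi, \emph{Characteristic epsilon cycles of $\ell$-adic sheaves on varieties}, arXiv:1911.02269.

\bibitem[Ta2]{Ta2} D. Takeuchi, \emph{On continuity of local epsilon factors of $\ell$-adic sheaves}, arXiv:2003.06931.

\bibitem[Ta3]{Ta3} D. Takeuchi, \emph{Symmetric bilinear forms and local epsilon factors of isolated singularities in positive characteristic}, arXiv:2010.11022.

\bibitem[Ya]{Ya} S. Yasuda, \emph{Local $\eps_0$-characters in torsion rings}, J. Th\'eor. Nombres Bordeaux 19 (2007).

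\bibitem[YZ]{YZ} E. Yang and Y. Zhao, \emph{On the relative twist formula of $\ell$-adic sheaves}, arXiv:1807.06930.

\end{thebibliography}

\end{document}
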